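\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\ent}{\mathrm H}
\newcommand{\dist}{\mathsf d}
\newcommand{\bfX}{\mathbf X}
\newcommand{\bfa}{\mathbf a}
\newcommand{\bfb}{\mathbf b}
\newcommand{\bfc}{\mathbf c}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\GL}{GL}

\title[A polynomial sum-product theorem for rings]{A polynomial sum-product theorem for rings of bounded characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

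\begin{document}

\begin{abstract}
We prove that in any associative ring of characteristic $m$, a finite set either grows under addition and multiplication or is close to a finite subring. The bounds are polynomial, and the exponent $O(\log m)$ is optimal. For finite sets, this makes a theorem of Krupi\'nski effective. In bounded characteristic, it removes the hypothesis on zero divisors from the sum-product theorem of Tao.

The difficulty is that nothing is assumed about zero divisors, non-concentration, or the rank of the ring.

The proof combines a dimension-free sum-product theorem for modules over finite rings with an argument which turns the resulting submodule into a subring.
\end{abstract}

\maketitle

\section{Introduction}

Let $m\geq 2$, and let $R$ be an associative ring satisfying $mR=0$. The ring need not be finite or commutative, and neither $R$ nor its subrings need have an identity. Let $A\subset R$ be finite and nonempty, and put
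\[
A+A=\{x+y:x,y\in A\},\qquad A\cdot A=\{xy:x,y\in A\}.
\]
We say that a finite additive subgroup $V\subset R$ \emph{$L$-controls} $A$ if $|V|\leq L|A|$ and $A$ meets at most $L$ cosets of $V$.

\begin{thm}\label{thm: main}
For every $K\geq 2$, at least one of the following holds.
\begin{enumerate}
\item $|A+A|>K|A|$ or $|A+A\cdot A|>K|A|$.
\item There is a finite subring $F\subset R$ which $K^{C_1\log m}$-controls $A$.
\end{enumerate}
The constant $C_1$ is absolute.
\end{thm}

For sets of units, we also obtain the theorem in its classical, homogeneous, form.

\begin{thm}\label{thm: units}
Suppose that $R$ has an identity and that $A\subset R^\times$. For every $K\geq2$, at least one of the following holds.
\begin{enumerate}
\item $|A+A|>K|A|$ or $|A\cdot A|>K|A|$.
\item There are a finite subring $F\subset R$ and some $\xi\in A$ so that both $\xi F$ and $F\xi$ \ $K^{C_1\log m}$-control $A$.
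\end{enumerate}
\end{thm}

The dependence on $m$ disappears when dilation by scalars is included.

\begin{thm}\label{thm: algebras}
Let $R$ be an algebra over a finite commutative ring $\Lambda$ with identity, and assume that $|A+\lambda A|\leq K|A|$ for all $\lambda\in\Lambda$. Then Theorems~\ref{thm: main} and~\ref{thm: units} hold with $K^{C_1}$ in place of $K^{C_1\log m}$, and $F$ may be taken to be a subalgebra.
\end{thm}

The exponent in Theorem~\ref{thm: main} has the right order. To see this, let $p\geq5$ be prime, give $\F_p^n$ the zero multiplication, and take $A=\{0,\ldots,\ell-1\}^n$ where $\ell=\lfloor\sqrt p\rfloor$. Part~(1) fails with $K=2^n$. A coset of a $k$-dimensional subspace contains at most $\ell^k$ points of $A$. If the subspace $L$-controls $A$, then $L\geq\ell^{n-k}$ and $L\geq\ell^{2k-n}$, so $L^3\geq \ell^n=K^{\log_2\ell}$.

Bourgain, Katz, and Tao~\cite{BKT} proved the sum-product theorem in finite fields. Tao~\cite{Tao} extended it to arbitrary rings, with polynomial bounds, provided $A-A$ contains few zero divisors. This leaves open even the Boolean ring $\F_2^n$, and matrix rings $\mathrm{Mat}_n(\F_2)$ of unbounded size. For particular rings with many zero divisors, there are growth theorems under non-concentration hypotheses; see Bourgain~\cite{Bou} and Tang and Zhang~\cite{TZ}.

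The closest result to Theorem~\ref{thm: main} is due to Krupi\'nski~\cite{Kru}. He showed that a $K$-approximate subring of a ring of characteristic $m$ is $C(K,m)$-commensurable with a subring. His proof is model theoretic and gives no bound on $C(K,m)$, and we know of no earlier explicit bound. When the multiplication is zero, Theorem~\ref{thm: main} reduces to Marton's conjecture. This was proved by Gowers, Green, Manners, and Tao~\cite{GGMT1,GGMT2} with exponent $O(m^3)$, and the theorem of Raghavan~\cite{Rag} gives the exponent $O(\log m\,\log\log 3K)$ in that case. Thus Theorem~\ref{thm: main} is the analogue of Marton's conjecture for rings.

Our strategy is taken from the work of Lindenstrauss, Mohammadi, and Yang~\cite{LMY} on unipotent orbits. They do not rule out obstructions to growth by a non-concentration hypothesis. Instead, they show that a set which fails to grow is close to a box invariant under scalars, with a loss linear in the exponent. They then show that this linear obstruction comes from an intermediate subgroup. Here the box is a submodule, and the intermediate subgroup is a subring. The argument has three phases. We first find a submodule $V$ which controls $A$ and contains a polynomial proportion of the products of its elements. We then pass to a large submodule, all of whose products lie in a small extension of $V$. Lastly, an extremal argument produces a subring.

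The constants in~\cite{LMY} depend on the dimension, whereas our rings have unbounded rank. We therefore need dimension-free tools, and no result of~\cite{LMY} is used as an input. The main new ingredient, in both of the first two phases, is that Strassen's algorithm~\cite{Str} bounds the entropy, or the rank, produced by a $k\times k$ matrix by $o(k^2)$ times that produced by a single entry.

Two limitations should be noted. Unlike~\cite{Kru}, we treat only finite sets, and we do not show that $F$ lies in a bounded sum-product set of $A$. We also say nothing about characteristic zero, where the example above shows that nilpotent rings must be allowed as a further obstruction.

\section{A sum-product theorem for modules}\label{sec: modules}

In this section we prove the first of our tools, which does not involve the multiplication of $R$. It is modeled on the metric sum-product theorem~\cite[Thm.~2.2]{LMY}. When $\Lambda$ is a finite quotient of the ring of integers of a local field, submodules of $\Lambda^n$ are the boxes of that theorem. We require small growth for all slopes, rather than for many slopes. In return, the constant depends on neither the ring nor the dimension.

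The scheme of repeatedly halving an entropic quantity is that of~\cite{GGMT1}, and conditioning on successive outputs of an invertible matrix is the device behind polar codes~\cite{Ari}. What differs here is the use of a uniformly random matrix of fixed size, whose cost is estimated by Strassen's algorithm.

Let $\Lambda$ be a finite ring with identity, not necessarily commutative, and let $M$ be a finite left $\Lambda$-module. We write $\ent$ for Shannon entropy. For random variables $Y,Z$ with values in a finite abelian group, put
\[
c(Y,Z)=\ent(\tilde Y+\tilde Z)-\ent(\tilde Z),
\]
where $\tilde Y,\tilde Z$ are independent copies of $Y,Z$. This is the mutual information between $\tilde Y$ and $\tilde Y+\tilde Z$, and it depends only on the two laws. For an $M$-valued random variable $X$, put
\[
D(X)=\max_{\lambda\in\Lambda}c(\lambda X,X).
\]

\begin{thm}\label{thm: modules}
For every $M$-valued random variable $X$ there is a submodule $V\subset M$ so that
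\[
\ent(X\bmod V)\leq C_2D(X)\quad\text{and}\quad \log|V|\leq \ent(X)+C_2D(X).
\]
The constant $C_2$ is absolute.
\end{thm}

We will apply this in the following form. Here and below, implied constants are absolute.

\begin{cor}\label{cor: modules}
Let $A\subset M$ be nonempty with $|A+A|\leq K|A|$, where $K\geq2$.
\begin{enumerate}
\item If $|A+\lambda A|\leq K|A|$ for all $\lambda\in\Lambda$, then some submodule $K^{O(1)}$-controls $A$.
\item If $\Lambda=\Z/m\Z$, then some submodule $K^{O(\log m)}$-controls $A$.
\end{enumerate}
\end{cor}

We begin with some standard inequalities.

\begin{lemma}\label{lem: calculus}
The quantity $c$ is non-negative and has the following properties.
\begin{enumerate}
\item $c(Y,W)\leq c(Y,Z)+c(Z,W)$.
\item $c(\phi Y,\phi Z)\leq c(Y,Z)$ for every additive homomorphism $\phi$.
\item If $Z_1,Z_2$ are independent, then
\[
c\bigl((Y_1,Y_2),(Z_1,Z_2)\bigr)\leq c(Y_1,Z_1)+c(Y_2,Z_2).
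\]
Equality holds if $Y_1,Y_2$ are also independent.
\item If $Y_1,Y_2$ are independent, then $c(Y_1+Y_2,Z)\leq c(Y_1,Z)+c(Y_2,Z)$.
\item $c(Z,Y)=c(Y,Z)+\ent(Z)-\ent(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For independent $Y,Z,W$, the Kaimanovich--Vershik inequality~\cite{KV} states that
\[
\ent(Y+Z+W)+\ent(Z)\leq \ent(Y+Z)+\ent(Z+W).
\]
This gives~(4). Since $\ent(Y+W)\leq\ent(Y+Z+W)$, it also gives~(1). Part~(2) is the data processing inequality, part~(3) is subadditivity of entropy, and part~(5) follows from the definition.
\end{proof}

Fix $X$, and write $D=D(X)$. Let $\bfX_j$ be a column of $j$ independent copies of $X$. Define the \emph{cost} of an $i\times j$ matrix $T$ over $\Lambda$ by
\[
\omega(T)=c(T\bfX_j,\bfX_i).
\]
In particular, $D=\max_\lambda\omega(\lambda)$. The cost is unchanged by permuting rows or columns. By Lemma~\ref{lem: calculus}(2), it does not increase when rows are deleted. Moreover,
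\begin{subequations}
\begin{align}
\label{eq: composition}&\omega(ST)\leq\omega(S)+\omega(T),\\
\label{eq: direct sum}&\omega(S\oplus T)=\omega(S)+\omega(T),\\
\label{eq: entries}&\omega(T)\leq\textstyle\sum_{a,b}\omega(T_{ab})\leq ijD.
\end{align}
\end{subequations}
For~\eqref{eq: composition}, use part~(1) of the lemma with the intermediate variable $S\bfX$, followed by part~(2). Equation~\eqref{eq: direct sum} is part~(3). For~\eqref{eq: entries}, use part~(4) to separate the columns and part~(3) to separate the entries of a column.

Writing $\lambda+\mu$ as the product $\begin{pmatrix}1&1\end{pmatrix}(\lambda\oplus\mu)\binom11$, we also get
\begin{equation}\label{eq: sum of scalars}
\omega(\lambda+\mu)\leq\omega(\lambda)+\omega(\mu)+4\omega(1).
\end{equation}

The next lemma improves on~\eqref{eq: entries}. The idea is that costs add exactly over independent inputs, while two inputs can be processed more cheaply together than separately.

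\begin{lemma}\label{lem: strassen}
Let $w_t$ be the largest cost of a $2^t\times2^t$ matrix over $\Lambda$. Then
\[
w_t\leq 20\,(7/2)^tD.
\]
\end{lemma}

\begin{proof}
Let $k=2^t\geq2$, and write a $k\times k$ matrix as $T=\bigl(\begin{smallmatrix}a&b\\ e&d\end{smallmatrix}\bigr)$ with blocks of size $k/2$. Given two columns $\binom xy$ and $\binom zw$, form Strassen's seven products
\begin{gather*}
p_1=(a+d)(x+w),\quad p_2=(e+d)x,\quad p_3=a(z-w),\quad p_4=d(y-x),\\
p_5=(a+b)w,\quad p_6=(e-a)(x+z),\quad p_7=(b-d)(y+w).
\end{gather*}
Using only distributivity, one checks that
\[
T\binom xy=\binom{p_1+p_4-p_5+p_7}{p_2+p_4},\qquad
T\binom zw=\binom{p_3+p_5}{p_1-p_2+p_3+p_6}.
\]
Hence
\begin{equation}\label{eq: strassen}
T\oplus T=E_1\,(T_1\oplus\cdots\oplus T_7)\,E_2,
\end{equation}
where each $T_s$ is a signed sum of blocks of $T$. After permuting rows and columns, $E_1$ and $E_2$ are direct sums of $k/2$ copies of a $4\times7$ and a $7\times4$ integer matrix, respectively. Each therefore has cost at most $14kD$.

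By~\eqref{eq: composition} and~\eqref{eq: direct sum}, we conclude that $2w_t\leq 7w_{t-1}+28\cdot2^tD$. Since $w_0=D$, induction gives $w_t\leq\bigl(20(7/2)^t-19\cdot2^t\bigr)D$.
\end{proof}

\begin{prop}\label{prop: halving}
For every $X$ there is an $M$-valued random variable $X'$ with
\[
D(X')\leq\tfrac12D(X)\quad\text{and}\quad c(X,X')+c(X',X)\ll D(X).
\]
\end{prop}

\begin{proof}
We may assume $D>0$. Put $t=80$ and $k=2^t$. Let $g$ be uniformly distributed on $\GL_k(\Lambda)$ and independent of $\bfX_k$. Let $Y_1,\ldots,Y_k$ be the entries of $g\bfX_k$, and set
\[
h_j=\ent(Y_j\mid g,Y_1,\ldots,Y_{j-1}).
\]

Fix $1\leq j<k$ for the moment, and write
\[
\cF=(g,Y_1,\ldots,Y_{j-1}),\qquad P=Y_j,\qquad Q=Y_{j+1}.
\]
The law of $g$ is invariant under exchanging rows $j$ and $j+1$, and under adding a left multiple of row $j+1$ to row $j$. Therefore, for every $\lambda\in\Lambda$,
\begin{equation}\label{eq: symmetry}
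\ent(P+\lambda Q\mid\cF)=\ent(Q\mid\cF)=h_j,\qquad \ent(P\mid \cF,Q)=h_{j+1}.
\end{equation}
In particular, $\sigma_j:=h_j-h_{j+1}\geq0$.

\smallskip\noindent\emph{Choice of $j$.}
Let $e(j)=h_1+\cdots+h_j-j\ent(X)$. Then $e(0)=0$, and $e(k)=0$ because $g$ is invertible. If $T$ consists of the first $j$ rows of a $k\times k$ matrix, then
\[
\ent(T\bfX_k)\leq j\ent(X)+\omega(T)\leq j\ent(X)+w_t.
\]
Thus $e(j)\leq w_t$ for all $j$.

Let $\sigma=\min_j\sigma_j$. The second differences of $e$ are the numbers $-\sigma_j$. Hence $e(j)-\frac12\sigma j(k-j)$ is concave and vanishes at $0$ and $k$, which gives $e(k/2)\geq\sigma k^2/8$. By Lemma~\ref{lem: strassen},
\begin{equation}\label{eq: sigma}
\sigma\leq 8w_t/k^2\leq160\,(7/8)^tD\leq D/108.
\end{equation}
From now on $j$ is an index with $\sigma_j=\sigma$. Let $X_z$ have the law of $P$ conditioned on $(\cF,Q)=z$. We will take $X'=X_z$ for a suitable $z$.

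\smallskip\noindent\emph{The size of $D(X_z)$.}
Let $P'$ be a copy of $P$ which is conditionally independent of $P$ given $(\cF,Q)$. Fix $\lambda\in\Lambda$. As in the arguments of Katz and Tao~\cite{KT}, we write one quantity in two ways:
\[
W:=P+\lambda P'=(P+\lambda Q)+\lambda(P'-Q).
\]
So $W$ is a function of $\zeta=(P,P')$, and also a function of $\zeta'=(P+\lambda Q,P'-Q)$. Submodularity of entropy gives
\[
\ent(W\mid\cF)+\ent(\zeta,\zeta'\mid\cF)\leq\ent(\zeta\mid\cF)+\ent(\zeta'\mid\cF).
\]
By~\eqref{eq: symmetry}, the right side is at most $4h_j$. The pair $(\zeta,\zeta')$ carries the same information as $(P,P',Q)$, so $\ent(\zeta,\zeta'\mid\cF)=h_j+2h_{j+1}$. It follows that
\[
\E_z\,c(\lambda X_z,X_z)=\ent(W\mid\cF,Q)-h_{j+1}\leq (3h_j-2h_{j+1})-h_{j+1}=3\sigma.
\]
This holds for each fixed $\lambda$. To pass to the maximum, apply~\eqref{eq: sum of scalars} to $X_z$ with $\lambda=\mu+(\lambda-\mu)$, and average over $\mu\in\Lambda$. We get
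\[
D(X_z)\leq 2\,\E_\mu\,c(\mu X_z,X_z)+4\,c(X_z,X_z).
\]
Together with~\eqref{eq: sigma}, this yields
\begin{equation}\label{eq: mean D}
\E_z\,D(X_z)\leq18\sigma\leq D/6.
\end{equation}

\smallskip\noindent\emph{The distance from $X$.}
Let $X_0$ be a copy of $X$ independent of everything else. Conditioning does not increase entropy, so~\eqref{eq: entries} gives
\[
\E_z\,c(X_z,X)\leq\ent(P+X_0\mid g)-\ent(X)\leq kD.
\]
Also $\E_z\ent(X_z)=h_{j+1}\geq h_k=\ent(X)-e(k-1)\geq\ent(X)-w_t$. By Lemma~\ref{lem: calculus}(5),
\begin{equation}\label{eq: mean distance}
\E_z\bigl(c(X_z,X)+c(X,X_z)\bigr)\leq 2kD+w_t\ll D.
\end{equation}
By Markov's inequality, there is a value of $z$ for which both quantities averaged in~\eqref{eq: mean D} and~\eqref{eq: mean distance} are at most three times the stated bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: modules}]
Iterating Proposition~\ref{prop: halving} gives $X^{(0)}=X,X^{(1)},\ldots$ with $D(X^{(n)})\leq2^{-n}D$. By Lemma~\ref{lem: calculus}(1), we have $c(X,X^{(n)})+c(X^{(n)},X)\ll D$ uniformly in $n$. Since $M$ is finite, a subsequence of the laws converges. By continuity, its limit $Z$ satisfies
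\[
D(Z)=0\quad\text{and}\quad c(X,Z)+c(Z,X)\ll D.
\]

As $c(Z,Z)=0$, the law of $y+Z$ is the same for all $y$ in the support of $Z$. Thus $Z$ is uniform on a coset of the subgroup $V$ generated by differences of points of its support. It follows that $c(Y,Z)=\ent(Y\bmod V)$ for every $Y$. Now $c(\lambda Z,Z)=0$ shows that $\lambda V\subset V$, so $V$ is a submodule. The theorem follows from
\[
c(X,Z)=\ent(X\bmod V)\quad\text{and}\quad c(Z,X)\geq\log|V|-\ent(X).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: modules}]
Let $X$ be uniform on $A$, so that $\omega(\lambda)\leq\log(|A+\lambda A|/|A|)$. In part~(1), this gives $D\leq\log K$. In part~(2), we have $\omega(1)\leq\log K$. By~\eqref{eq: composition} and~\eqref{eq: sum of scalars},
\[
\omega(2n)\leq\omega(n)+6\omega(1)\quad\text{and}\quad\omega(n+1)\leq\omega(n)+5\omega(1).
\]
Binary expansion then gives $D\ll\log m\,\log K$.

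Let $V$ be given by Theorem~\ref{thm: modules}. Then $|V|\leq e^{C_2D}|A|$, and some coset of $V$ contains a subset $A_0\subset A$ with $|A_0|\geq e^{-C_2D}|A|$. If $A$ meets $N$ cosets of $V$, then $N|A_0|\leq|A+A_0|\leq K|A|$. Hence $N\leq Ke^{C_2D}$.
\end{proof}

\section{Proof of Theorem~\ref{thm: main}}\label{sec: proof}

We prove Theorems~\ref{thm: main}, \ref{thm: units}, and~\ref{thm: algebras} together. For the first two, put $\Lambda=\Z/m\Z$. In every case $R$ is a $\Lambda$-algebra, and the submodule generated by $A$ is finite.

Assume that part~(1) of the theorem in question fails. By Corollary~\ref{cor: modules}, there is a finite submodule $V\subset R$ which $L$-controls $A$. Here $L=K^{O(\log m)}$, or $L=K^{O(1)}$ in the case of Theorem~\ref{thm: algebras}, and we may assume $L\geq K$.

For finite submodules $U,W\subset R$, let $UW$ be the additive group generated by all products $uw$; it is again a finite submodule. Put
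\[
\dist(U,W)=\log[U:U\cap W]+\log[W:U\cap W].
\]
This is a metric. If $U$ $L$-controls $A$ and $\dist(U,W)\leq s$, then $W$ $e^sL$-controls $A$. For a homomorphism $f$ between finite modules, put $\rk f=\log|\im f|$. We have $\rk(f\pm f')\leq\rk f+\rk f'$.

The passage from submodules to subalgebras is the following statement, which is proved in \S\ref{sec: improve} and \S\ref{sec: subring}.

\begin{thm}\label{thm: subring}
Let $V\subset R$ be a finite submodule, and suppose that
\begin{equation}\label{eq: many products}
\bigl|\{(x,y)\in V\times V:xy\in V\}\bigr|\geq e^{-r}|V|^2.
\end{equation}
Then there is a finite subalgebra $F\subset R$ with $\dist(V,F)\ll r$.
\end{thm}

For $x\in R$, let $\rho_V(x)$ be the rank of the map $V\to R/V$, $y\mapsto xy+V$. Then $\rho_V$ is subadditive, and the left side of~\eqref{eq: many products} equals
\begin{equation}\label{eq: count}
|V|\sum_{x\in V}e^{-\rho_V(x)}.
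\end{equation}

\subsection{A submodule with many internal products}\label{sec: initial}
We first deduce Theorem~\ref{thm: main} from Theorem~\ref{thm: subring}.

Choose $A_0\subset A$ lying in one coset of $V$, with $|A_0|\geq|A|/L$. Since $|A_0+A\cdot A|\leq K|A|$, the set $A\cdot A$ meets at most $KL\leq L^2$ cosets of $V$. Put $V_0=A_0-A_0$. Then $V_0\subset V$ and $|V_0|\geq L^{-2}|V|$. A product of two elements of $V_0$ is a signed sum of four elements of $A\cdot A$, so $V_0\cdot V_0$ meets at most $L^8$ cosets of $V$.

For $x\in V_0$, the homomorphism $y\mapsto xy+V$ thus takes at most $L^8$ values on $V_0$. One of its fibers, and hence its kernel, has at least $L^{-10}|V|$ elements. That is, $\rho_V(x)\leq10\log L$ for all $x\in V_0$.

By~\eqref{eq: count}, the hypothesis~\eqref{eq: many products} holds with $r=12\log L$. The subalgebra $F$ provided by Theorem~\ref{thm: subring} therefore $L^{O(1)}$-controls $A$. This gives Theorem~\ref{thm: main} and the corresponding part of Theorem~\ref{thm: algebras}.

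\subsection{From many products to all products}\label{sec: improve}
Let $V$ satisfy~\eqref{eq: many products}. We will find finite submodules $V_1\subset V\subset Q$ so that
\begin{equation}\label{eq: sandwich}
V_1V_1\subset Q\quad\text{and}\quad\log[Q:V_1]\ll r.
\end{equation}
Over a field, this is the linear comparison between the slice rank and the analytic rank of a trilinear form; see~\cite{AKZ,CM,Lam}. We need it for modules. The first step below follows Lampert~\cite{Lam}, and the second replaces the theorem of Flanders~\cite{Fla} on spaces of matrices of bounded rank.

Let $(x,y)$ be uniformly distributed on the set in~\eqref{eq: many products}. Then
\[
2\log|V|-r\leq\ent(x)+\ent(y\mid x)\leq2\log|V|-\E\,\rho_V(x),
\]
so $\E\,\rho_V(x)\leq r$. Put $U_y=\{x\in V:xy\in V\}$. The same argument with the variables exchanged gives $\E\log[V:U_y]\leq r$. Given $y$, the variable $x$ is uniform on $U_y$. We may therefore fix $y$ so that the submodule $U=U_y$ satisfies
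\[
\log[V:U]+\E_{u\in U}\,\rho_V(u)\leq2r.
\]
Write $x\in U$ as $u+(x-u)$ and average over $u\in U$. We obtain
\begin{equation}\label{eq: bounded rank}
\log[V:U]\leq2r\quad\text{and}\quad\rho_V(x)\leq4r\quad\text{for all $x\in U$}.
\end{equation}

\begin{prop}\label{prop: flanders}
Let $M,N$ be finite modules, and let $\cL$ be an additive group of homomorphisms $M\to N$ with $\rk f\leq s$ for all $f\in\cL$. Then there are submodules $M'\subset M$ and $N'\subset N$ so that $f(M')\subset N'$ for all $f\in\cL$, and
\[
\log[M:M']+\log|N'|\leq2^{13}s.
\]
\end{prop}

\begin{proof}
Put $k=2^{11}$. It suffices to find $M_1\subset M$ and $N_1\subset N$ with
\[
\log[M:M_1]+\log|N_1|\leq2ks,
\]
so that every induced map $\bar f:M_1\to N/N_1$ has rank at most $s/2$. Indeed, we may then repeat the construction with $M_1$ and $N/N_1$. The induced maps vanish once their ranks are less than $\log2$, and the total loss is at most $4ks$.

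An $i\times j$ matrix with entries in $\cL$ defines a homomorphism $M^j\to N^i$. The factorization~\eqref{eq: strassen} remains valid for such matrices, and the $T_s$ have entries in $\cL$ because $\cL$ is a group. Hence $2\rk T\leq\rk T_1+\cdots+\rk T_7$. By induction, every $2^t\times2^t$ matrix over $\cL$ has rank at most $(7/2)^ts$.

Let $\varphi(i,j)$ be the mean rank of an $i\times j$ matrix whose entries are independent and uniform on $\cL$, with $\varphi(i,0)=\varphi(0,j)=0$. The $k^2$ numbers
\[
\Delta(i,j)=\varphi(i+1,j+1)-\varphi(i,j+1)-\varphi(i+1,j)+\varphi(i,j),\qquad 0\leq i,j<k,
\]
add up to $\varphi(k,k)$. So for some $i,j$ we have $\Delta(i,j)\leq(7/8)^{11}s\leq s/4$.

Consider a random $(i+1)\times(j+1)$ matrix
\[
G=\begin{pmatrix}\bfa&\bfb\\ \bfc&y\end{pmatrix},
\]
where $\bfa$ is $i\times j$ and $y\in\cL$. Put $M_1=\bfb^{-1}(\im\bfa)$ and $N_1=\bfc(\ker\bfa)$. Then $\log[M:M_1]\leq\rk\bfb\leq ks$ and $\log|N_1|\leq\rk\bfc\leq ks$. Define $\psi:M_1\to N/N_1$ by $\psi(x)=\bfc u+N_1$, where $u$ is any solution of $\bfa u=\bfb x$. Note that $M_1$, $N_1$, and $\psi$ do not depend on $y$.

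The image of $G$ projects onto the image of $\begin{pmatrix}\bfa&\bfb\end{pmatrix}$. The kernel of this projection is $\{\bfc u+yx:\bfa u+\bfb x=0\}$. It contains $N_1$, and modulo $N_1$ it equals the image of $\bar y-\psi$. Therefore
\[
\rk G=\rk\begin{pmatrix}\bfa&\bfb\end{pmatrix}+\log|N_1|+\rk(\bar y-\psi).
\]
Similarly, $\rk\binom{\bfa}{\bfc}=\rk\bfa+\log|N_1|$. Taking means gives $\Delta(i,j)=\E\rk(\bar y-\psi)$.

Fix $\bfa,\bfb,\bfc$ so that $\E_y\rk(\bar y-\psi)\leq s/4$. For $f\in\cL$, we have
\[
\bar f=(\overline{y+f}-\psi)-(\bar y-\psi),
\]
and $y+f$ is uniform on $\cL$. Averaging over $y$ gives $\rk\bar f\leq s/2$, as required.
\end{proof}

In view of~\eqref{eq: bounded rank}, we may apply the proposition with $s=4r$ to the maps
\[
V\to(V+VV)/V,\qquad y\mapsto xy+V\qquad(x\in U).
\]
Let $Q\supset V$ be the preimage of $N'$, and let $V_1=U\cap M'$. Then $V_1V_1\subset UM'\subset Q$, and $\log[Q:V_1]\leq2r+2^{15}r$. This proves~\eqref{eq: sandwich}.

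\subsection{From a small extension to a subring}\label{sec: subring}
We now adapt the method of atoms of Hamidoune~\cite{Ham}. In earlier linear versions of this method, such as~\cite{BL}, one translates an atom by invertible elements. We use instead the kernel and the image of a linear map, so no invertible elements are needed.

For a finite submodule $B\subset R$, put
\[
T(B)=V_1+B+V_1B\quad\text{and}\quad\Phi(B)=2\log|T(B)|-\log|B|.
\]
Since $\Phi(B)\geq\log|T(B)|\geq\log|B|$, the function $\Phi$ takes only finitely many values below any given bound. So it attains its minimum. Among the minimizers, let $F$ have the least cardinality, and write $T=T(F)$.

We claim that $F$ is closed under multiplication. Fix $h\in F$, and set
\[
F^-=\{x\in F:xh\in F\}\quad\text{and}\quad F^+=F+Fh.
\]
Consider the map $(x,y)\mapsto xh+y$. On $F\times F$, its image is $F^+$ and its kernel is isomorphic to $F^-$. Hence
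\begin{equation}\label{eq: exact}
|F^-|\,|F^+|=|F|^2.
\end{equation}

On $T\times T$, its image is $T+Th$. This equals $T(F^+)$, because $V_1h\subset V_1F$. Its kernel is isomorphic to $\{x\in T:xh\in T\}$. This submodule contains $V_1$, again because $V_1h\subset V_1F$. It contains $F^-$ by definition. It also contains $V_1F^-$, since $V_1(F^-h)\subset V_1F$. Thus it contains $T(F^-)$, and
\begin{equation}\label{eq: submodular}
|T(F^-)|\,|T(F^+)|\leq|T|^2.
\end{equation}

By~\eqref{eq: exact} and~\eqref{eq: submodular}, we have $\Phi(F^-)+\Phi(F^+)\leq2\Phi(F)$. So $F^-$ is a minimizer as well, and the choice of $F$ forces $F^-=F$. In other words $Fh\subset F$, which proves the claim.

It remains to compare $F$ with $V$. By~\eqref{eq: sandwich}, we have $T(V_1)\subset Q$. Hence $\Phi(F)\leq\Phi(V_1)\leq2\log|Q|-\log|V_1|$, which may be rewritten as
\[
[T:F]\,[T:V_1]\leq[Q:V_1]^2.
\]
Since $F+V_1\subset T$, it follows that $\dist(V_1,F)\leq2\log[Q:V_1]$. Thus
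\[
\dist(V,F)\leq3\log[Q:V_1]\ll r.
\]
This proves Theorem~\ref{thm: subring}, and with it Theorem~\ref{thm: main}.\qed

\subsection{Sets of units}
We finally prove Theorem~\ref{thm: units} and the remaining part of Theorem~\ref{thm: algebras}. Thus $A\subset R^\times$ and $|A\cdot A|\leq K|A|$, and $V$ $L$-controls $A$. Write $U\sim W$ if $\dist(U,W)\ll\log L$. This relation is preserved under multiplication by a unit on either side, and we will use its transitivity a bounded number of times.

For units $a,b$, the set $aA\cap bA$ meets at most $L^2$ cosets of $aV\cap bV$. Consequently, if $|aA\cap bA|\geq L^{-O(1)}|A|$, then $aV\sim bV$. In the same way, $|aA\cap Ab|\geq L^{-O(1)}|A|$ implies $aV\sim Vb$.

By the Cauchy--Schwarz inequality,
\[
\sum_{a,b\in A}|aA\cap bA|\geq\frac{|A|^4}{|A\cdot A|}\geq\frac{|A|^3}{K}.
\]
So for some $b\in A$, at least $|A|/2K$ elements $a\in A$ satisfy $|aA\cap bA|\geq|A|/2K$. Among these, choose a subset $A_1$ lying in one coset of $V$, with $|A_1|\geq|A|/(2KL)$. Then
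\begin{equation}\label{eq: left translates}
aV\sim a'V\quad\text{for all $a,a'\in A_1$}.
\end{equation}

A second application of the Cauchy--Schwarz inequality gives
\[
\sum_{a,\xi\in A_1}|aA_1\cap A_1\xi|\geq\frac{|A_1|^4}{K|A|}.
\]
Hence $aV\sim V\xi$ for some $a,\xi\in A_1$. By~\eqref{eq: left translates}, we get $\xi V\sim V\xi$. Put $W=\xi^{-1}V$, so that $W\sim V\xi^{-1}$.

For every $x\in\xi^{-1}A_1$, we have $xV\sim V$ by~\eqref{eq: left translates}. Therefore
\[
xW\sim xV\xi^{-1}\sim V\xi^{-1}\sim W,
\]
and so $\rho_W(x)\ll\log L$. By subadditivity, the same bound holds on $\xi^{-1}(A_1-A_1)$, which is a subset of $W$ of size at least $L^{-O(1)}|W|$.

In view of~\eqref{eq: count}, Theorem~\ref{thm: subring} applies to $W$ with $r\ll\log L$. It gives a finite subalgebra $F\sim W$. Then $\xi F\sim V$ and $F\xi\sim V$, so both $\xi F$ and $F\xi$ $L^{O(1)}$-control $A$.\qed

\end{document}
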